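\documentclass[reqno,11pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbQ}{{\mathbb{Q}}}
\newcommand{\cB}{{\mathcal{B}}}
\newcommand{\cK}{{\mathcal{K}}}
\newcommand{\cR}{{\mathcal{R}}}
\newcommand{\cN}{{\mathcal{N}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\begin{document}

\title[Bernstein's constants have no closed form]{Bernstein's constants for
the best polynomial approximation of $|x|^p$ have no closed form}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Bernstein constant $\mu(p)=\lim n^pE_n(|x|^p)$, as a function
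of $p$, is differentially transcendental over a field that contains
$\Gamma'/\Gamma$ and all Dirichlet series. Hence there is no finite formula for
it in terms of elementary, gamma, zeta and $L$-functions. The proof is based on
an expansion of $\mu(p)$ for large $p$ with infinitely many exponentially small
terms. We also prove the conjecture of Nazarov, Peherstorfer, Volberg and
Yuditskii on the extremal entire function, and show that this function is
differentially transcendental for each fixed $p$, including $p=1$.
\end{abstract}

\section{Introduction}

Let $E_n(p)$ be the error of the best uniform approximation of $|x|^p$ on
$[-1,1]$ by polynomials of degree $n$, where $p>0$ is not an even integer.
S.~N.~Bernstein \cite{Be1,Be2} proved that the limit
\begin{equation}\label{mu}
\mu(p)=\lim_{n\to\infty}n^pE_n(p)>0
\end{equation}
exists. It equals the uniform distance on $\bbR$ from $|x|^p$ to the class $\cB$
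of entire functions of exponential type at most $1$. He also found that
\begin{equation}\label{bern}
m(p):=\frac{\mu(p)}{|\sin\frac{\pi p}2|}\sim\frac{\Gamma(p)}{\pi},
\qquad p\to\infty .
\end{equation}
By a theorem of D.~Lubinsky \cite{L}, the nearest function $F_p\in\cB$ is unique,
and it is the locally uniform limit of $n^pP_n(z/n)$, where $P_n$ are the
extremal polynomials. R.~Varga and A.~Carpenter \cite{VC} computed
$\mu(1)=0.2801694990\ldots$ and thereby refuted Bernstein's guess
$1/(2\sqrt\pi)$. For more recent work on $F_p$ and $\mu(p)$ see \cite{Re}.

The neighboring problems all have explicit answers. In the metrics $L^1$ and
$L^2$ the constants analogous to $m(p)$ are
$$
\frac{8\,\Gamma(p+1)}{\pi}\sum_{k\ge0}\frac{(-1)^k}{(2k+1)^{p+2}}
\qquad\text{and}\qquad
\frac{2\,\Gamma(p+1)}{\sqrt{\pi(2p+1)}}
$$
(Nikolskii, Bernstein, Raitsin; see \cite{Ga}). For uniform rational
approximation H.~Stahl \cite{St} obtained the constant
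$2^{2+p}|\sin\frac{\pi p}2|$. On $[-1,-a]\cup[a,1]$ with $a>0$ the constant is a
gamma factor, and the limit of the extremal polynomials was found by F.~Nazarov,
F.~Peherstorfer, A.~Volberg and P.~Yuditskii \cite{NPVY}. For $a=0$ their method
leads to a nonlinear equation for a conformal map. They stated the resulting
description of $F_p$ as a conjecture \cite[Conjecture 7.1]{NPVY} and left open
whether the equation has an explicit solution.

\begin{problem}\label{p1}
Is there a closed formula for $\mu(p)$?
\end{problem}

\begin{problem}\label{p2}
Prove the conjecture of \cite{NPVY}. Can its equation be solved explicitly?
\end{problem}

We prove the conjecture and answer both questions in the negative, in the sense
of H\"older's theorem on the gamma function \cite{Ho}. A function $y$ is
\emph{differentially algebraic} over a differential field if
$P(y,y',\dots,y^{(n)})=0$ for some nonzero polynomial $P$ with coefficients in
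this field. Otherwise it is \emph{differentially transcendental}. Being
differentially algebraic is transitive. It is preserved by field operations,
differentiation, integration, and substitution into exponential, logarithmic,
algebraic, elliptic or Bessel functions.

We call a germ $a(p)$ at $+\infty$ \emph{tame} if there is $\delta>0$ such that,
for every $\varepsilon>0$, it extends holomorphically and with at most power
growth to
\begin{equation}\label{sector}
-\tfrac\pi2+\varepsilon<\arg p<\tfrac\pi2+\delta,\qquad |p|>R_\varepsilon .
\end{equation}
Examples are $p^\alpha$, $\log p$ and $(\Gamma'/\Gamma)(ap+b)$ with $a>0$. Let
$\cR$ be the ring generated by all tame germs and all Dirichlet series
$\sum d_ne^{-\tau_np}$, $\tau_n\uparrow+\infty$, that converge absolutely for
large $p$. Let $\cK$ be its field of fractions.

\begin{theorem}\label{main}
The function $m(p)$ extends to a real analytic function on $(0,\infty)$, and it
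is differentially transcendental over $\cK$.

In particular, on no interval does $\mu(p)$ satisfy a nontrivial algebraic
differential equation whose coefficients are polynomials in $p$, in finitely many
functions $\Gamma(ap+b)$, $\zeta(ap+b,c)$, $L(ap+b,\chi)$, and in their
derivatives. Here $a\in\bbR\setminus\{0\}$, $b\in\bbC$, $c>0$, $\zeta(s,c)$ is
the Hurwitz zeta function and $\chi$ is a Dirichlet character.
\end{theorem}

Thus no formula of the kind listed above exists for $\mu(p)$. The theorem
concerns the function $\mu$. It makes no claim about the arithmetic nature of a
single value such as $\mu(1)$.

The obstruction is visible in the following refinement of \eqref{bern}. Let
$\lambda_0(p)$ be the largest eigenvalue of the integral operator on
$L^2(0,\infty)$ with the kernel
\begin{equation}\label{kernel}
\frac{(xy)^{p/2}e^{-(x+y)/2}}{\Gamma(p)\,(x+y)},
\end{equation}
and let $b_k=(1+2/k)^k$. The sequence $b_k=3,\,4,\,\frac{125}{27},\dots$
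increases to $e^2$.

\begin{theorem}\label{asym}
The germ $\lambda_0$ is tame, and there are nonzero tame germs $c_k,d_5,d_7$ such
that, for every $K\ge1$ and some $C=C(K)$,
\begin{equation}\label{exp}
\frac{\pi\,m(p)}{2\,\Gamma(p)}=\lambda_0(p)+\sum_{k=1}^K\frac{c_k(p)}{b_k^{\,p}}
+\frac{d_5(p)}{5^p}+\frac{d_7(p)}{7^p}+O\Big(\frac{p^C}{b_{K+1}^{\,p}}\Big)
\end{equation}
as $p\to+\infty$. Here $\lambda_0\to\frac12$ and $c_1\to\frac3{32}$. Every
derivative of the remainder is $O(e^{\varepsilon p}b_{K+1}^{-p})$ for each
$\varepsilon>0$.
\end{theorem}

Our answer to Problem \ref{p2} holds for each fixed $p$. Consider the integrals
\begin{equation}\label{U}
U(z)=\int_0^\infty\frac{x^\alpha R(e^{-ax})}{x^2+z^2}\,dx,\qquad \Re z>0,
\end{equation}
where $\alpha\in\bbR$, $a>0$, $R$ is rational, $R(0)=0$, and the numerator is
integrable. Such integrals give the best $L^1$ approximation of $|x|^p$, see
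\cite{L}, and also $\Gamma'/\Gamma$, by Binet's formula.

\begin{theorem}\label{func}
Let $p>0$ not be an even integer. Then
\begin{equation}\label{F}
F_p(z)=z^p+(-1)^{[p/2]}\mu(p)\cosh\psi(iz),\qquad \Re z>0,
\end{equation}
where $\psi=u+iv$ is the unique conformal map of the upper half-plane that
satisfies \eqref{norm} below and
$$
m(p)\sin v(x)\sinh u(x)=x^p,\qquad x>0 .
$$
The function $F_p$ is differentially transcendental over the differential field
generated by $z$ and all integrals \eqref{U}. The functions $\psi$ and $v$
satisfy no algebraic differential equation with polynomial coefficients.
\end{theorem}

By contrast, the extremal function of H\"ormander and Bernhardsson, which solves
a related problem in the Paley--Wiener space, was recently shown to satisfy a
linear differential equation \cite{BORS}.

The proof of Theorem \ref{main} has three steps.
\begin{itemize}
\item[1.] We characterize $m(p)$ by the conformal map (Section 2) and deduce that
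it is analytic in $p$ (Section 3).
\item[2.] For large $p$ the equation for the map is an exponentially small
perturbation of the eigenvalue problem for \eqref{kernel}. The first correction
alone produces all the terms of \eqref{exp} (Sections 4 and 5).
\item[3.] The exponents $\log b_k$ have a finite limit and span an
infinite-dimensional space over $\bbQ$. This is incompatible with a differential
equation over $\cK$ (Section 6).
\end{itemize}
The transcendence of $F_p$ is proved in Section 7 by a different argument.

Step 1 starts from the conformal maps of \cite{NPVY}. Approximating a Chebyshev
error by an eigenvalue of a Hankel operator is the idea of the
Carath\'eodory--Fej\'er method \cite{GT}. Step 3 adapts Ostrowski's argument for
Dirichlet series \cite{O}; for series whose exponents have a finite limit, see
Grigoriev and Singer \cite{GS} and Cano \cite{Ca}. The two derivations used in
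Section 7 are modeled on the exponential torus and the alien derivations of Ramis
and \'Ecalle, see \cite{Ec}.

We repeatedly use the following classical fact.
\begin{itemize}
\item[(W)] If a function is holomorphic and of power growth near infinity in a
sector of opening greater than $\pi$, and is exponentially small on one interior
ray, then it vanishes identically.
\end{itemize}
Indeed, a harmonic measure estimate spreads the decay to every closed subsector,
and Carlson's theorem \cite[\S5.8]{Ti} applies. The letters $C,c$ denote positive
constants that may change from line to line.

\section{Extremal Function via Conformal Mapping}

To include even $p$, put
$$
\ell_p(z)=\frac{z^p-z^{2k}}{\sin\frac{\pi p}2},\qquad \Re z\ge0,
$$
where $2k$ is a positive even integer nearest to $p$. We keep $k$ fixed when $p$
varies in a small neighborhood. This function is holomorphic in $p$, also at
$p=2k$, and $\Im\ell_p(iy)=y^p$ for $p,y>0$. From now on $m(p)$ is the uniform
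distance from $\ell_p(|x|)$ to $\cB$. This agrees with \eqref{bern}. It is enough
to consider approximants that are even and real.

Fix an even Schwartz function $\varphi$ whose Fourier transform is supported in
$[-1,1]$ and equals $1$ near $0$. Then $\ell_p(|\cdot|)*\varphi\in\cB$. Put
$$
e_p=\ell_p(|\cdot|)*\varphi-\ell_p .
$$
All moments of $\varphi$ of positive order vanish. So, by Taylor's formula,
$e_p(z)$ decays faster than any power in each half-strip $\Re z>0$,
$|\Im z|<C$, locally uniformly in complex $p$. Since $m(p)$ is the distance from
$e_p(|x|)$ to $\cB\cap L^\infty$, it is continuous in $p$. It is attained, and
hence it is positive.

\begin{lemma}\label{jensen}
Let $0=x_0<x_1<\dots$ and $x_k=(k-1)\pi+o(1)$. Let $D\in\cB$ be even, real and
bounded on $\bbR$. It is impossible that $(-1)^kD(x_k)>0$ for all $k\geq0$. If
$D(x_k)=0$ for all $k$, then $D\equiv0$.
\end{lemma}

\begin{proof}
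In both cases $D$ has distinct zeros $\pm\xi_k$ with $0<\xi_k\le x_k$, $k\ge1$.
By Stirling's formula,
$$
2\sum_{0<x_k<r}\log\frac r{x_k}=\frac{2r}\pi+(1+o(1))\log r .
$$
If $D\not\equiv0$, then Jensen's formula and the bound $|D(z)|\le Ce^{|\Im z|}$
show that the left side is at most $2r/\pi+O(1)$, a contradiction.
\end{proof}

\begin{theorem}\label{conf}
For every $p>0$ there is a conformal map $\psi=u+iv$ of the upper half-plane into
itself, continuous up to $\bbR$, such that
\begin{gather}
\psi(-\bar\zeta)=-\overline{\psi(\zeta)},\qquad \psi(0)=0,\qquad
\psi(\zeta)=\zeta+i\pi+o(1),\quad\zeta\to\infty,\label{norm}\\
L\sin v(x)\sinh u(x)=x^p,\qquad x>0,\label{eq}
\end{gather}
with $L=m(p)$. Conversely, let $\psi$ be holomorphic in the upper half-plane and
continuous up to $\bbR$, and let it satisfy \eqref{norm} and \eqref{eq} with some
$L>0$. Then $L=m(p)$, and $\ell_p(z)+L\cosh\psi(iz)$ is a best approximant to
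$\ell_p(|x|)$.
\end{theorem}

\begin{proof}
We begin with the converse. By \eqref{eq} and the symmetry, the function
$G(z)=\ell_p(z)+L\cosh\psi(iz)$ is real on both axes. By reflection it extends to
an even entire function, and $G\in\cB$ by \eqref{norm}. For $x\ge0$ we have
$G-\ell_p=L\cos\phi$, where $\phi(x)=-i\psi(ix)$ is real, $\phi(0)=0$ and
$\phi(x)=x+\pi+o(1)$. Let $x_k$ be the first point at which $\phi=k\pi$. If
$G_1$ had an error less than $L$, then $G-G_1$ would contradict
Lemma \ref{jensen}.

Now we prove existence. Let $\Pi$ be the open first quadrant, and first let $p$
not be even. Let $P$ be the best approximant of degree $2n>p$ to $|x|^p$ on
$[-1,-a]\cup[a,1]$, and let $E$ be its error. By
\cite[Theorem 5.1, its proof, and Remark 5.2]{NPVY},
$$
P(z)=z^p+(-1)^{[p/2]}E\cos\phi(z),
$$
where $\phi:\Pi\to\Pi$ is univalent, $0<\Re\phi(iy)<\pi$ for $y>0$, and
$\cos\phi(0)\ge1$. Moreover, the coefficient of $y^{2j}$ in $(-1)^{[p/2]}P(iy)$
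is negative for $p<2j\le2n$. Let $a\to0$, replace $z$ by $z/2n$, and let
$n\to\infty$, using Lubinsky's theorem. We obtain a best approximant $G$ to
$\ell_p$ such that $f=(G-\ell_p)/m(p)$ has the following properties:
\begin{itemize}
\item[(i)] $f(0)=1$;
\item[(ii)] the Taylor coefficients of $G(iy)$ of order greater than $p+2$ are
nonpositive;
\item[(iii)] $f=\cos\phi$, where $\phi:\Pi\to\Pi$ is univalent and
$0<\Re\phi(iy)<\pi$ for $y>0$.
\end{itemize}
For (i), note that $|f|\le1$ on $[0,\infty)$. For (iii), note that
$\Im f(iy)=-y^p/m(p)<0$. So near the imaginary half-axis the maps are given by
one fixed branch of $\arccos$ and converge, and the theorems of Vitali and
Hurwitz apply in $\Pi$. For even $p$ we take non-even $p_n\to p$ and pass to the
limit once more. This is possible because the functions
$G_n-\ell_{p_n}(|\cdot|)*\varphi$ are bounded in $\cB\cap L^\infty$. The
properties (i)--(iii) persist.

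Since $f$ is continuous in $\overline\Pi$, so is $\phi$. It is real on
$[0,\infty)$, and $\phi(0)=0$ by (i) and (iii). By reflection it becomes a
conformal map of the right half-plane into itself. Put
$\psi(\zeta)=i\phi(-i\zeta)$. Then \eqref{eq} and the first two conditions in
\eqref{norm} hold, and $0<v<\pi$ on $\bbR\setminus\{0\}$.

The function $G$ is not a polynomial, because $G-\ell_p$ is bounded on
$(0,\infty)$. By (ii), $\cosh u(x)\cos v(x)=\Re f(ix)$ tends to $-\infty$ faster
than any power of $x$. By \eqref{eq}, the even function $\rho=\pi-v$ then decays
faster than any power. The Nevanlinna representation and the symmetry give
\begin{equation}\label{nev}
\psi(\zeta)=b\zeta+i\pi-\frac1\pi\int_\bbR\frac{\rho(x)\,dx}{x-\zeta},
\qquad b\ge0 .
\end{equation}
So $\psi=b\zeta+i\pi+O(1/\zeta)$ in each sector $\delta<\arg\zeta<\pi-\delta$,
and $G$ has exponential type $b\le1$. If $b<b_1<1$, then $b_1^pG(z/b_1)$, after
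the addition of a polynomial, would be a better approximant in $\cB$. Hence
$b=1$.

Finally, $e^{-\zeta}G(-i\zeta)$ is of exponential type and tends to $-m(p)/2$
along the rays $\arg\zeta=\pm\pi/4$. By the Phragm\'en--Lindel\"of principle it
does so uniformly between them. Thus $\cosh\psi=-\frac12e^\zeta(1+o(1))$ in this
sector. Using the symmetry, we conclude that $\psi$ continues holomorphically,
for large $|\zeta|$, across both real half-axes, and that
\begin{equation}\label{wide}
\psi(\zeta)=\zeta+i\pi+o(1),\qquad -\tfrac\pi4\le\arg\zeta\le\tfrac{5\pi}4 .
\end{equation}
This completes the proof of \eqref{norm}.
\end{proof}

Since $F_p$ is unique, Theorem \ref{conf} proves \eqref{F} and the uniqueness of
$\psi$.

\section{Dependence on the Exponent}

\begin{theorem}\label{anal}
The function $m(p)$ is real analytic on $(0,\infty)$.
\end{theorem}

\begin{proof}
Fix $p_0>0$ and let $\phi(z)=-i\psi(iz)$ be the corresponding map. On
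$(0,\infty)$ we have $\phi'>0$ by univalence and $\phi(x)\ge x$ by \eqref{nev}.
Also $\phi(z)=z+\pi+O(1/z)$ in half-strips. Define $x_k$ by $\phi(x_k)=k\pi$.

Let $PW$ be the space of even functions in $\cB\cap L^2(\bbR)$. For $D\in PW$ and
complex $E,p$ put
$$
e(z)=e_p(z)+D(z)-E\cos z .
$$
The extremal error $m(p_0)\cos\phi$ has this form with $p=p_0$, $E=m(p_0)$ and
some $D_0\in PW$, because $\cos\phi(x)+\cos x=O(1/x)$. Its critical points $x_k$,
$k\ge1$, are uniformly nondegenerate. So for $(D,E,p)$ near $(D_0,m(p_0),p_0)$
the function $e$ has exactly one critical point $\tilde x_k$ in a disc of fixed
radius about each of them. Put $\tilde x_0=0$ and
$$
\Xi(D,E,p)=\big(e(\tilde x_k)-(-1)^kE\big)_{k\ge0}.
$$
For large $k$ the $k$-th entry is bounded by a constant times the maximum of
$|D+e_p|$ on the $k$-th disc. By the Plancherel--P\'olya inequality, $\Xi$ is a
locally bounded, hence holomorphic, map into $\ell^2$.

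Its derivative in $(D,E)$ at the base point is
$$
(D,E)\mapsto\big(D(x_k)-E\cos x_k-(-1)^kE\big)_{k\ge0}.
$$
Sampling at the points $(k-1)\pi$, $k\ge1$, is an isomorphism of $PW$ onto
$\ell^2$. Moving these points to $x_k$ is a compact perturbation. We have added
one unknown and one coordinate, so the derivative is a Fredholm operator of index
zero. It is injective by Lemma \ref{jensen}, applied to $\pm(D-E\cos z)$ with
real $D,E$. The implicit function theorem gives a holomorphic solution
$D(p),E(p)$ of $\Xi=0$, real for real $p$.

For real $p$ near $p_0$ we claim that $|e|\le E(p)$ on $[0,\infty)$. This is
clear near the points $\tilde x_k$, $k\ge1$, and away from all the nodes. Near
$0$ we have $e(x)=E-\ell_p(x)+O(x^2)$, uniformly in $p$. If $p_0\le2$, then
$\ell_p(x)/x^2\to+\infty$ as $(x,p)\to(0,p_0)$. If $p_0>2$, then $e''(x)$ is
jointly continuous at $x=0$, $e'(0)=0$, and $e''(0)<0$ at the base point because
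$\phi(x)\ge x$. In both cases the claim follows. Since
$\tilde x_k=(k-1)\pi+o(1)$, Lemma \ref{jensen} shows that $m(p)=E(p)$.
\end{proof}

\section{A Linear Problem}

Put $\Phi(\omega)=1+\omega-e^\omega$, $\Phi_0(s)=e^s-1-s$, and
$$
\nu(\xi)=\frac{p^p}{\Gamma(p)}\xi^pe^{-p\xi}=A(p)e^{p\Phi(\log\xi)},\qquad
A(p)=\frac{p^pe^{-p}}{\Gamma(p)}\sim\sqrt{\frac p{2\pi}} .
$$
Here $p$ may be complex, with $|\arg p|\le3\pi/4$. We use contours $\gamma$ of
the form $\log\eta=s+i\theta(s)$, $s\in\bbR$, with $\theta(0)=0$ and
$|\theta'|\le1/10$. Powers are computed with this branch of the logarithm. We
assume that
\begin{equation}\label{good}
\Re\big(p\,\Phi(\log\eta)\big)\le-c|p|\Phi_0(s)\ \text{ on }\gamma,\qquad
\int_\gamma\nu\,d\eta=1 .
\end{equation}
The second condition holds for all contours below, by Cauchy's theorem for real
$p$ and by analytic continuation otherwise. Put
$\|r\|_1=\int_\gamma|r|\,(1+|\eta|^{-1})|d\eta|$. Then \eqref{good} gives
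\begin{equation}\label{conc}
\|\nu\|_1=O(1),\qquad \|(\eta-1)\nu\|_1=O(|p|^{-1/2}).
\end{equation}
We say that $\zeta$ is \emph{separated} from $\gamma$ if
$|\zeta-\eta|\ge c(|\zeta|+|\eta|)$ for all $\eta\in\gamma$. The points of
$-\gamma$ are separated. For a density $\sigma$ on $\gamma$ write
$$
S(\zeta)=\int_\gamma\frac{\sigma(\eta)\,d\eta}{\eta-\zeta},\qquad h(\xi)=S(-\xi).
$$

\begin{lemma}\label{lin}
If $\epsilon=|p|^{-1/2}+\|r\|_1$ is small enough, then the problem
\begin{equation}\label{linear}
\lambda\sigma=\nu h+r\ \text{ on }\gamma,\qquad h(1)=\tfrac12,
\end{equation}
has a unique solution $(\lambda,\sigma)$ with $\sup_\gamma|(1+\xi)h(\xi)-1|$
below a small fixed constant. It is holomorphic in $(p,r)$. Uniformly for $\zeta$
separated from $\gamma$,
\begin{equation}\label{linest}
\lambda=\tfrac12+O(\epsilon),\qquad (1-\zeta)S(\zeta)=1+O(\epsilon).
\end{equation}
\end{lemma}

\begin{proof}
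Put $g=(1+\xi)h$. By the identity
$$
\frac{1+\xi}{\xi+\eta}=\frac2{1+\eta}+\frac{\xi-1}{\xi+\eta}\cdot\frac{\eta-1}{\eta+1},
$$
problem \eqref{linear} is equivalent to
$$
\lambda=2\int_\gamma\frac{\nu h+r}{1+\eta}\,d\eta,\qquad
g(\xi)=1+\frac1\lambda\int_\gamma\frac{\xi-1}{\xi+\eta}\cdot
\frac{\eta-1}{\eta+1}\,(\nu h+r)\,d\eta .
$$
By \eqref{conc}, the first formula gives
$\lambda=\frac12+O(\epsilon+\sup|g-1|)$. If $-\xi$ is separated, then
$|\xi-1|/|\xi+\eta|\le C(1+|\eta|^{-1})$. Hence the second formula defines a
contraction on a small ball about $g=1$ in the supremum norm, and the integral in
it is $O(\epsilon)$. Taking $\xi=-\zeta$ gives \eqref{linest}.
\end{proof}

For large real $p$, $\gamma=(0,\infty)$ and $r=0$, denote the solution by
$\lambda_0,\sigma_0$, and its transforms by $S_0,h_0$. Since $h_0>0$, the
substitution $x=p\xi$ shows that $\lambda_0$ is the largest eigenvalue of
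\eqref{kernel}. We write $S^\pm(\xi)=S(\xi\pm i0)$, so that
$S^+-S^-=2\pi i\sigma$.

\begin{lemma}\label{low}
For large real $p$ we have $|S_0^\pm(\xi)|\ge h_0(\xi)$ for all $\xi>0$.
\end{lemma}

\begin{proof}
We have $(\log h_0)''\le h_0''/h_0\le2/\xi^2$ and $(\log\nu)''=-p/\xi^2$. So
$\sigma_0=\nu h_0/\lambda_0$ is log-concave. Extend it by zero to the negative
axis and put $\vartheta=\arg S_0^+\in(0,\pi)$. Then
$$
\cot\vartheta(\xi)=\frac1\pi\int_0^\infty
\frac{\sigma_0(\xi+s)-\sigma_0(\xi-s)}{\sigma_0(\xi)}\,\frac{ds}s
$$
is nonincreasing, so $\vartheta$ is nondecreasing. The exponential representation
of $S_0$ now gives
$$
\log\frac{|S_0^+(\xi)|}{S_0(-\xi)}=\frac{2\xi}\pi\int_0^\infty
\frac{\vartheta(s)-\vartheta(\xi)}{s^2-\xi^2}\,ds\ge0 .\qedhere
$$
\end{proof}

For $k\ge1$ and $1\le j\le3$ put $\xi_*=k/(k+2j)$. Note that
\begin{equation}\label{saddle}
\nu(\xi)^ke^{-2jp\xi}=A(p)^k\,\xi_*^{kp}\,e^{kp\,\Phi(\log(\xi/\xi_*))}.
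\end{equation}
Define
$$
B(p)=\frac{\lambda_0}{\int_0^\infty\sigma_0h_0\,d\xi},\qquad
J_{k,j}(p)=\xi_*^{-kp}\int_0^\infty
\frac{\sigma_0^k\,h_0^{2j+1}}{(S_0^-)^{k+2j-1}}\,e^{-2jp\xi}\,d\xi .
$$

\begin{lemma}\label{tame}
The germs $\lambda_0$, $B$ and $J_{k,j}$ are tame. As $p\to+\infty$, $B\to1$ and
\begin{equation}\label{J}
J_{k,j}(p)\sim\frac{2^k\xi_*}{\sqrt k}\,
\frac{(1-\xi_*)^{k+2j-1}}{(1+\xi_*)^{k+2j+1}}\Big(\frac p{2\pi}\Big)^{(k-1)/2}.
\end{equation}
\end{lemma}

\begin{proof}
For small $\kappa>0$ take the two contours
$$
\gamma:\ \log\eta=s-i\kappa\min(s,1),\qquad
\gamma':\ \log(\xi/\xi_*)=s-i\kappa\min(s,2).
$$
Let $\omega=s-i\kappa t$, where $t=\min(s,1)$ or $t=\min(s,2)$. Then
$$
\Re\Phi(\omega)=-\Phi_0(s)+e^s(1-\cos\kappa t),\qquad
\Im\Phi(\omega)=e^s\sin\kappa t-\kappa t .
$$
We have $e^s(t^2+|t|^3)\le C\Phi_0(s)$ and $t(e^s-1)\asymp\Phi_0(s)$. Hence
$\Re\Phi=-\Phi_0\,(1+O(\kappa^2))$ and $\Im\Phi\asymp\kappa\Phi_0$. So there are
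absolute constants $C_1,c_1>0$ such that $\Re(p\Phi(\omega))\le-c_\kappa|p|\Phi_0(s)$
whenever
\begin{equation}\label{sk}
-\tfrac\pi2+C_1\kappa\le\arg p\le\tfrac\pi2+c_1\kappa .
\end{equation}
Thus Lemma \ref{lin}, with $r=0$, applies on $\gamma$ for large $|p|$ in this
sector. It gives $\lambda\to\frac12$ and $\int_\gamma\sigma h\,d\eta\to\frac12$.

In the logarithmic plane $\gamma'$ lies below $\gamma$, at a vertical distance
between $\kappa\min(1,|\log\xi_*|)$ and $3\kappa$. So $\gamma'$ and $-\gamma'$
are separated from $\gamma$. By \eqref{linest}, on $\gamma'$ both $(1+\xi)h(\xi)$
and $(1-\xi)S(\xi)$ equal $1+O(|p|^{-1/2})$. Hence the integral
\begin{equation}\label{Jc}
\Big(\frac{A(p)}\lambda\Big)^k\int_{\gamma'}
e^{kp\,\Phi(\log(\xi/\xi_*))}\,\frac{h(\xi)^{k+2j+1}}{S(\xi)^{k+2j-1}}\,d\xi
\end{equation}
is holomorphic and of power growth in \eqref{sk}. By Laplace's method, for real
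$p$ it has the asymptotics \eqref{J}.

We claim that, for large real $p$, the numbers $\lambda$,
$\int_\gamma\sigma h\,d\eta$ and \eqref{Jc} equal $\lambda_0$,
$\int_0^\infty\sigma_0h_0\,d\xi$ and $J_{k,j}$. Let $\theta$ be the function that
defines $\gamma$. Replace it by $\tau\theta(\max(s,-T))$, where $0\le\tau\le1$
and $T>0$, and move $\gamma'$ so that its vertical distance from $\gamma$ is
unchanged. For real $p$, condition \eqref{good} and the separation hold uniformly
in $\tau$ and $T$.

For fixed $T$, a small change of $\tau$ moves the contours by a uniformly small
amount in the logarithmic plane. The function $h$ is holomorphic in the region
swept out, and \eqref{linest} holds for it there. By Cauchy's theorem and the
uniqueness in Lemma \ref{lin}, its continuation is the solution on the new
contour, and the three numbers do not change. So they do not depend on $\tau$.

For $\tau=0$ we have $\gamma=(0,\infty)$, and $\gamma'$ lies in the lower
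half-plane. There $S_0$ has no zeros and $|S_0(\zeta)|\ge c_p/(1+|\zeta|)$. We
push $\gamma'$ up to the axis and obtain $J_{k,j}$ by \eqref{saddle}. For
$\tau=1$ we let $T\to\infty$. Each iterate of the contraction in Lemma \ref{lin}
converges by dominated convergence, and the contraction rate is uniform. This
proves the claim.

Consequently, the functions obtained for different $\kappa$ continue one another.
One fixed $\kappa$ together with an arbitrarily small $\kappa$ covers the sectors
\eqref{sector}.
\end{proof}

\section{Asymptotics}

In this section $\gamma=(0,\infty)$. We look for the map of Theorem \ref{conf} in
the form
\begin{equation}\label{ansatz}
\psi(\zeta)=\zeta+\log S(\zeta/p)-\log S(-\zeta/p).
\end{equation}
Put
$$
W=\frac{h^2}{S^+S^-},\qquad q=e^{-2p\xi}W .
$$
For real $p$, $\sigma>0$ and $x=p\xi$, a direct computation gives
$$
\sin v(x)\sinh u(x)=\Im\cosh\psi(x)=\frac{\pi e^x\sigma(\xi)}{2h(\xi)}\,(1-q(\xi)).
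$$
So \eqref{eq} holds with $L=2\lambda\Gamma(p)/\pi$ if $\lambda\sigma=\nu h/(1-q)$.
This is problem \eqref{linear} with
\begin{equation}\label{nonlin}
r=\cN(p,\sigma):=\frac{\nu h\,q}{1-q}.
\end{equation}

Let $H$ be the Sobolev space of functions with two derivatives in $L^2$. Let $X$
be the space of functions $\sigma$ that vanish on the negative axis, with the
norm $\|(1+\xi)\sigma\|_{H(\bbR)}$. Note that $\|r\|_1\le C\|r\|_X$.

\begin{lemma}\label{pert}
There is $N$ with the following property. For large real $p_0$ and complex $p$
with $|p-p_0|\le p_0^{-N}$, the system \eqref{linear}, \eqref{nonlin} has a
solution that is holomorphic in $p$, with $\lambda$ bounded. For real $p$ we have
$\lambda=\pi m(p)/(2\Gamma(p))$ and
\begin{equation}\label{first}
\lambda=\lambda_0+B(p)\int_0^\infty\sigma_0h_0\,\frac{q_0}{1-q_0}\,d\xi
+O(p^C9^{-p}),
\end{equation}
where $q_0$ is computed from $\sigma_0$.
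\end{lemma}

\begin{proof}
Let $\sigma(p,r)$ be the solution of \eqref{linear} for $|p-p_0|\le1$ and
$\|r\|_X\le c$. Since $|h^{(j)}(\xi)|\le j!\,\xi^{-j}\|\sigma\|_1$, the formula
$\sigma=(\nu h+r)/\lambda$ gives $\|\sigma\|_X\le p_0^C$. By Cauchy's estimates,
$\sigma(p,r)$ is Lipschitz on a smaller set, with constant $p_0^C$.

The Cauchy projections are bounded on $H(\bbR)$, and
$$
(1+\zeta)S(\zeta)=\int\frac{(1+\eta)\sigma(\eta)}{\eta-\zeta}\,d\eta-\int\sigma\,d\eta .
$$
Hence $(1+\xi)S^\pm$ and $(1+\xi)h$ are bounded linear functions of $\sigma\in X$
with values in the Banach algebra $\bbC+H(0,\infty)$. This algebra embeds in the
space of bounded functions with bounded derivative. At the base point
$(p,r)=(p_0,0)$, Lemma \ref{low} gives $|(1+\xi)S^\pm|\ge\frac12$ and
$0<W=W_0\le1$.

Therefore, if $N_1$ is large and $|p-p_0|+\|r\|_X\le p_0^{-N_1}$, then $W$ is a
holomorphic function of $(p,r)$ with values in this algebra. Its norm is at most
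$p_0^C$, and $|(W-W_0)'|\le1$. Also $W(0)=1$, because $\sigma(0)=0$. So
$|W|\le1+\xi$, and thus
$$
|q|\le e^{-\xi},\qquad |1-q|\ge\tfrac12\min(\xi,1).
$$
Differentiating \eqref{nonlin} twice and using $\max\xi e^{1-3\xi}=\frac13$, we
get
$$
\|\cN(p,\sigma(p,r))\|_X\le p_0^C\sup_{\xi>0}(\xi^{-C}+\xi^C)\,|\nu(\xi)e^{-2p\xi}|
\le p_0^C3^{-p_0}.
$$
By Cauchy's estimates, $r\mapsto\cN(p,\sigma(p,r))$ is a contraction of the ball
$\|r\|_X\le p_0^{-N}$, where $N=N_1+1$, with Lipschitz constant $p_0^C3^{-p_0}$.
Its fixed point is holomorphic in $p$. For real $p$ it is real, and
\begin{equation}\label{rr}
\|r\|_X\le p^C3^{-p},\qquad \|r-\cN(p,\sigma_0)\|_X\le p^C9^{-p}.
\end{equation}

For real $p$ we have $h>0$ and $0<q<1$ on $(0,\infty)$, so $\sigma>0$. Then $S$
is a Stieltjes function. It is continuous and nonzero up to the cut, and
$\zeta S(\zeta)\to-\int\sigma$ uniformly at infinity. So \eqref{ansatz}, with
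principal logarithms, satisfies \eqref{norm}. The converse part of
Theorem \ref{conf} gives $m(p)=2\lambda\Gamma(p)/\pi$.

Finally, multiply \eqref{linear} by $h_0$ and integrate. Since
$\nu h_0=\lambda_0\sigma_0$ and $\int\sigma_0h=\int\sigma h_0$, we get
$$
(\lambda-\lambda_0)\int\sigma h_0\,d\xi=\int rh_0\,d\xi .
$$
Together with \eqref{rr}, this proves \eqref{first}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{asym}]
We drop the index $0$ from $\sigma_0,h_0,S_0,q_0$. By Lemma \ref{low},
$|h/S^\pm|\le1$ and $0<q\le e^{-2p\xi}$. In \eqref{first} write
$$
\frac q{1-q}=q+q^2+q^3+\frac{q^4}{1-q}.
$$
By \eqref{saddle} with $k=1$ and $j=4$, the last term contributes $O(p^C9^{-p})$.

For $j=2,3$ we have
$$
\Big|q^j-e^{-2jp\xi}\Big(\frac h{S^-}\Big)^{2j}\Big|\le2\pi j\,e^{-2jp\xi}\,\frac\sigma h .
$$
Also $\int\nu^2e^{-4p\xi}d\xi=O(p^C9^{-p})$ by \eqref{saddle}. So, up to
$O(p^C9^{-p})$, the terms $q^2$ and $q^3$ contribute $BJ_{1,2}5^{-p}$ and
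$BJ_{1,3}7^{-p}$.

In the term $q$ we substitute
$$
\frac1{S^+}=\sum_{k=1}^K\frac{(-2\pi i\sigma)^{k-1}}{(S^-)^k}
+\frac{(-2\pi i\sigma)^K}{(S^-)^KS^+}.
$$
For $j=1$ we have $\xi_*^k=1/b_k$. So the $k$-th term contributes
$(-2\pi i)^{k-1}BJ_{k,1}b_k^{-p}$. The contribution of the last term is at most
$$
C\int_0^\infty\nu^{K+1}e^{-2p\xi}\,d\xi=O(p^Cb_{K+1}^{-p}).
$$
Since $b_{K+1}<e^2<9$, we obtain \eqref{exp} with
$$
c_k=(-2\pi i)^{k-1}BJ_{k,1},\qquad d_5=BJ_{1,2},\qquad d_7=BJ_{1,3}.
$$
By Lemma \ref{tame} these germs are tame and nonzero, and $c_1\to3/32$.

The remainder in \eqref{exp} is holomorphic and bounded by $p_0^C$ in the disc
$|p-p_0|\le p_0^{-N}$, and it is $O(p_0^Cb_{K+1}^{-p_0})$ on the real diameter.
By the two-constants theorem, for every $\varepsilon>0$ it is
$O(e^{\varepsilon p_0}b_{K+1}^{-p_0})$ in a concentric disc of radius
$c_\varepsilon p_0^{-N}$. Cauchy's estimates give the assertion on derivatives.
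\end{proof}

\begin{remark}
The operator \eqref{kernel} is positive. Its trace is $\frac12$, and the trace of
its square is $p/(4p+2)$. Hence $\lambda_0=\frac12-\frac1{8p}+O(p^{-2})$. So the
relative correction to \eqref{bern} begins with $-1/(4p)$.
\end{remark}

\section{Transcendence of the Constant}

For a smooth germ $a$ at $+\infty$ we write $a=O_*(e^{-sp})$ if $a$ and each of
its derivatives are $O(e^{-s'p})$ for all $s'<s$. Tame germs form a differential
ring, and they are $O_*(1)$. We say that $a$ \emph{has order} $s$ if
$$
a=a_0e^{-sp}+O_*(e^{-s_1p})\quad\text{with $s_1>s$ and $a_0\ne0$ tame.}
$$
By (W), such a germ is not $O_*(e^{-s'p})$ for any $s'>s$. In particular it is
nonzero, and its order is unique.

An element of $\cR$ is a finite sum of products of tame germs and Dirichlet
series. Collecting equal exponents, we write it as $\sum a_ne^{-\tau_np}$ with
tame $a_n$ and $\tau_n\uparrow\infty$. If it is nonzero, then it has an order,
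namely the least $\tau_n$ with $a_n\ne0$.

\begin{lemma}\label{ostr}
Let $0\le\beta_1<\beta_2<\dots$ converge to $\beta<\infty$ and span an
infinite-dimensional space over $\bbQ$. Let $z_k=a_ke^{-\beta_kp}$ with nonzero
tame $a_k$, and put $y_k=z_1+\dots+z_{k-1}$. Suppose that
$$
y-y_k=O_*(e^{-\beta_kp})\quad\text{for all }k .
$$
Then $P(y)$ has an order for every nonzero differential polynomial $P$ over
$\cR$. In particular, $P(y)\neq0$.
\end{lemma}

\begin{proof}
We use induction on the total degree of $P$. The case of degree zero was just
noted. For a multi-index $\alpha$, let $P_\alpha=\partial^\alpha P/\alpha!$,
where the partial derivatives are taken in the variables $y,y',\dots$ For
$|\alpha|\ge1$, let $s_\alpha$ be the order of $P_\alpha(y)$. It exists by
induction, and we put $s_\alpha=\infty$ if $P_\alpha=0$. Taylor's formula gives
\begin{equation}\label{taylor}
P(y_k)=P(y)+\sum_{|\alpha|\ge1}P_\alpha(y)\prod_j\big((y_k-y)^{(j)}\big)^{\alpha_j}.
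\end{equation}
Put
$$
t_k=\min_{|\alpha|\ge1}(s_\alpha+|\alpha|\beta_k),\qquad
t=\min_{|\alpha|\ge1}(s_\alpha+|\alpha|\beta)=\lim t_k .
$$
Then $P(y_k)-P(y)=O_*(e^{-t_kp})$, and $P(y_k)\in\cR$. If some $P(y_k)$ has order
less than $t_k$, then $P(y)$ has the same order and we are done. Otherwise
$P(y)=O_*(e^{-tp})$. We show that this is impossible.

Among the multi-indices at which the minimum $t$ is attained, choose $\alpha^0$
with $|\alpha^0|$ largest, and put $s=s_{\alpha^0}$. Lower one positive entry of
$\alpha^0$ by one to get $\alpha'$, and put $Q=P_{\alpha'}$. Then
$$
Q(y)=O_*(e^{-(s+\beta)p}).
$$
For $\alpha'=0$ this is our assumption on $P(y)$. Otherwise it follows from the
definition of $t$.

Each $Q_\delta$ is a positive multiple of $P_{\alpha'+\delta}$. For $|\delta|=1$
the germs $Q_\delta(y)$ have orders at least $s$, and one of them has order $s$.
For $|\delta|\ge2$ the choice of $\alpha^0$ gives
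$s_{\alpha'+\delta}+|\delta|\beta>s+\beta$, and for large $k$ this remains true
with $|\delta|\beta_k$ in place of $|\delta|\beta$. Now apply \eqref{taylor} to
$Q$. For large $k$ we get
$$
Q(y_k)=-e^{-sp}\Lambda z_k+O_*(e^{-s'_kp}),\qquad s'_k>s+\beta_k,
$$
where $\Lambda$ is a nonzero linear differential operator with tame coefficients,
independent of $k$. The $z_k$ have different orders, so they are linearly
independent. Hence $\Lambda z_k=0$ for only finitely many $k$. Thus $Q(y_k)$ has
order $s+\beta_k$ for all large $k$.

On the other hand, the order of $Q(y_k)\in\cR$ has the form
$\tau+n_1\beta_1+\dots+n_{k-1}\beta_{k-1}$. Here the $n_j$ are nonnegative
integers, and $\tau$ is an exponent of one of the coefficients of $Q$. Since
$\tau\le s+\beta$, it belongs to a fixed finite set $T$. So for all large $k$ the
number $\beta_k$ lies in the $\bbQ$-span of $T$, $s$ and
$\beta_1,\dots,\beta_{k-1}$. Then all the $\beta_k$ span a finite-dimensional
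space, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Analyticity is Theorem \ref{anal}. Arrange the distinct numbers $0$, $\log5$,
$\log7$ and $\log b_k$, $k\ge1$, in one increasing sequence. It converges to $2$.
If $k+2$ is an odd prime, then this prime occurs in $b_k=(k+2)^k/k^k$ and in no
earlier $b_j$. So the span over $\bbQ$ is infinite-dimensional. By
Theorem \ref{asym}, Lemma \ref{ostr} applies to $y=\pi m/(2\Gamma)$. Thus $y$ is
differentially transcendental over $\cK$. Since $\Gamma'/\Gamma$ is tame, so is
$m$ differentially transcendental over $\cK$.

For $a>0$ the functions $\Gamma(ap+b)$, $\zeta(ap+b,c)$ and $L(ap+b,\chi)$ are
differentially algebraic over $\cK$. For $a<0$ the same follows from the
reflection formula and Hurwitz's formula. These functions are meromorphic in
$\bbC$. So an equation for $\mu$ on an interval continues analytically to an
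equation for $\pm\sin(\pi p/2)\,m(p)$ on a half-line. By transitivity, $m$ would
then be differentially algebraic over $\cK$.
\end{proof}

\section{And of the Extremal Function}

It remains to prove the transcendence statements in Theorem \ref{func}. Fix $p$,
put $\zeta=iz$, and regard all functions as germs at $\zeta=+\infty$.

Consider pairs $(a_+,a_-)$ with two properties. First, for some $\delta>0$ the
function $a_\pm$ is holomorphic and of power growth near infinity in the sector
$-\delta<\pm\arg\zeta<\pi+\delta$. Second, $a_+-a_-$ is exponentially small on
the positive axis. By (W), $a_+=0$ if and only if $a_-=0$. So the functions $a_+$
form a differential ring $\mathcal P$, and $a_+\mapsto a_-$ is an injective
differential homomorphism. The ring $\mathcal P$ contains the following
functions.
\begin{itemize}
\item The powers $\zeta^\alpha$, with $a_-=a_+$.
\item The integrals $U$ of \eqref{U}, continued from the upper half-plane by
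rotating the tail of the contour. By the Plemelj formula,
$U_+-U_-=\pi i\,\zeta^{\alpha-1}R(e^{-a\zeta})$.
\item The functions $e^{\pm\chi}$, where $\chi=\psi-\zeta-i\pi$ and
$\chi_-(\zeta)=\overline{\chi(\bar\zeta)}$. Indeed, $\chi$ is bounded by
\eqref{wide}, and $\chi-\chi_-=2i(v-\pi)$ is exponentially small by \eqref{eq}.
\end{itemize}

By (W), a finite sum $\sum a_je^{s_j\zeta}$, with $a_j\in\mathcal P$ and distinct
real $s_j$, determines its coefficients. So on the field of fractions of the ring
of such sums we can define an embedding $T$ and a derivation $D_0$ by
$$
T\sum a_je^{s_j\zeta}=\sum a_{j,-}e^{s_j\zeta},\qquad
D_0\sum a_je^{s_j\zeta}=\sum s_ja_je^{s_j\zeta}.
$$
Both commute with $d/d\zeta$. Put $w=e^\psi=-e^\zeta e^\chi$ and $g=\cosh\psi$.
Then $D_0w=w$. Also $Tg(\zeta)=\overline{g(\bar\zeta)}$, so \eqref{eq} reads
\begin{equation}\label{stokes}
Tg=g-2i\zeta^p/m(p).
\end{equation}

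Let $K_0$ be the field generated by all $\zeta^\alpha$ and $e^{s\zeta}$ with real
$\alpha,s$. Take finitely many integrals $U_1,\dots,U_n$ of the form \eqref{U}.
Let $K$ be the differential field that they generate over $K_0$, and let
$\mathcal F$ be the differential field generated by $w$ over $K$.

The map $T$ fixes $K_0$ and shifts the vector $Y=(g,U_1,\dots,U_n)$ by a vector
$b\in K_0^{n+1}$. Let $P$ be a differential polynomial over $K_0$ with $P(Y)=0$.
Applying $T^j$, we get $P(Y+jb)=0$ for all integers $j\ge0$, and hence for all
$j\in\bbC$. Differentiate in $j$ at $0$. We see that $Y\mapsto b$ defines a
derivation that kills $K_0$ and commutes with $d/d\zeta$. It extends uniquely to
$\mathcal F$, because $w+1/w=2g$, and the extension still commutes with
$d/d\zeta$. By \eqref{stokes}, a constant multiple $D_1$ of this derivation
satisfies
$$
D_1K_0=0,\qquad D_1U_i\in K_0,\qquad D_1\psi=\zeta^pV(\psi),\quad V=\frac1{\sinh},
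$$
where $D\psi$ means $Dw/w$.

The derivation $D_0$ preserves $K_0$ and $\mathcal F$, kills $\zeta^p$ and the
$U_i$, and has $D_0\psi=1$. Put $D_{k+1}=[D_0,D_k]$ for $k\geq1$. By induction,
$$
D_kK_0=0,\qquad D_kU_i\in K_0,\qquad D_k\psi=\zeta^pV^{(k-1)}(\psi).
$$
Therefore the commutator $[D_1,D_k]$ kills $K$, and
$$
[D_1,D_k]\,w=\zeta^{2p}\,w\,\big(VV^{(k)}-V'V^{(k-1)}\big)(\psi).
$$
For $k\ge2$ the function $VV^{(k)}-V'V^{(k-1)}$ has a pole of exact order $k+2$
at the origin. So the germs $[D_1,D_k]w$, $k\ge2$, are linearly independent over
$\bbC$.

Suppose that $P(w)=0$ for a nonzero differential polynomial $P$ over $K$, and
choose $P$ of least total degree. Applying $[D_1,D_k]$, we see that all these
germs solve the equation
$$
\sum_j\frac{\partial P}{\partial w^{(j)}}(w)\,y^{(j)}=0 .
$$
By minimality, not all of its coefficients vanish. So its solutions form a
finite-dimensional space, a contradiction.

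Hence $w$ is differentially transcendental over $K$. So are $\psi$ and, by
\eqref{F}, $F_p$. If $v$ were differentially algebraic over $\bbC(x)$, then so
would be $u$, by \eqref{eq}, and therefore $\psi=u+iv$. Theorem \ref{func} is
proved.

\end{document}
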